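\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HALVE}{\textsc{Halve}}
\newcommand{\SCALE}{\textsc{Scale}}
\newcommand{\R}{\mathbb{R}}

\title{Distributed Equilibrium Computation and Edge Coloring\\ by Packet Halving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two problems in the LOCAL model of distributed computing: finding pure Nash equilibria of singleton congestion games, and edge coloring. Suppose that a player pays the load of her resource plus a player-specific integer constant, and that each resource is available to at most $\Delta$ players. We give a deterministic algorithm that finds an exact equilibrium in $O(\Delta^2)$ rounds. This covers stable orientations and stable assignments, where the best previous bounds were $O(\Delta^4)$ and $O(\rho\Delta^4)$, with $\rho$ the number of resources per player. The algorithm carries the packet halving method of Harks and Tan-Timmermans over to the distributed setting. Stopped early, it gives an equilibrium up to an additive error $K$ in $O(1+(\Delta/K)^2)$ rounds.

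We then use these approximate equilibria to color the edges of an $n$-node graph of maximum degree $\Delta$. We obtain a $(2\Delta-1)$-edge coloring in $O(\log^5\Delta+\log^* n)$ rounds and, for fixed $\varepsilon>0$, a $(2+\varepsilon)\Delta$-edge coloring in $O(\log^3\Delta+\log^* n)$ rounds. For both problems, the best previous bound of this form that we know of is $O(\log^{12}\Delta+\log^* n)$.
\end{abstract}

\section{Introduction}

Congestion games always have pure Nash equilibria (Rosenthal~\cite{Ros}). Being in equilibrium is a local condition, as each player only has to inspect her own resources. It is therefore natural to ask how far information has to travel before an equilibrium is \emph{found}. The basic case is a singleton game in which every player chooses one resource and pays its load. In distributed computing its equilibria are called \emph{stable assignments}. If the players are the edges of a graph and choose one of their endpoints, they are called \emph{stable orientations}.

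Let $\Delta$ bound the number of players that can use a resource. The following is known about running times that do not depend on the size of the network.
(1)~Czygrinow et al.~\cite{CHSW} found stable orientations in $O(\Delta^5)$ rounds.
(2)~Brandt, Keller, Rybicki, Suomela and Uitto~\cite{BKRSU} improved this to $O(\Delta^4)$. They obtained $O(\rho\Delta^4)$ for stable assignments with at most $\rho$ resources per player, and they proved a lower bound of $\Omega(\Delta)$.
(3)~Balliu, Brandt, Kuhn and Olivetti~\cite{BBKO} computed orientations that are stable up to a relative error of about $\varepsilon$ in $\mathrm{poly}(\varepsilon^{-1}\log\Delta)$ rounds. From this they derived a $(2\Delta-1)$-edge coloring in $O(\log^{12}\Delta+\log^*n)$ rounds.
To our knowledge, it has remained open whether the exponent $4$ in (2) or the exponent $12$ in (3) can be lowered. We lower both.

\subsection{Our Results and Techniques}

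\paragraph{Singleton Congestion Games.}
We allow costs of the form $\ell_e+b_{i,e}$, where $\ell_e$ is the load of resource $e$ and $b_{i,e}$ is a player-specific constant. For integer constants we compute a pure Nash equilibrium in $O(\Delta^2)$ rounds, however many resources a player has (Theorem~\ref{thm:main}). For real constants and $K\ge129$, we compute a profile that is an equilibrium up to an additive error $K$ in $O(1+(\Delta/K)^2)$ rounds. This bound contains no logarithmic factor.

The starting point is the sequential algorithm of Harks and Tan-Timmermans~\cite{HT} for splittable singleton games. They let demand move in packets and halve the packet size repeatedly. A sensitivity bound shows that the next equilibrium is only a few packets away from the current one, so each repair is cheap. At the end, the exact equilibrium is recovered from one with small packets.

We follow this plan, but their sensitivity bound grows with the numbers of players and resources, which a local algorithm cannot afford. We therefore equip every resource with a \emph{price} and track two errors separately. The \emph{residual} of a resource is its load minus its price. The \emph{gap} of a player is the amount by which her choice is suboptimal at the current prices. If the gaps are small and the residuals are at most $W$, there is an exact equilibrium whose loads differ from the current ones by at most $W$, in a network of any size (Theorem~\ref{thm:sens}). This suggests keeping the gaps small from the very beginning and scaling only the residuals. One iteration halves $W$. It raises every price by less than $W$, and resources release their players in packets of size roughly $W$. In early iterations prices move far but packets are large. In late iterations packets are small but prices hardly move.

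The main difficulty lies inside an iteration. A player may find the resource she wants occupied every time she asks, and her gap then keeps growing. We sort players into classes by their gaps and reserve a further part of each resource's capacity for each further class. A player can then only be held up by a whole packet of players of at least her own class. As a consequence, the time needed to reach a class doubles from one class to the next.

Altogether, we go from $\Delta^4$ to $\Delta^2$ and remove the dependence on $\rho$. We do not close the remaining distance to the lower bound $\Omega(\Delta)$.

\paragraph{Edge Coloring.}
As observed in~\cite{BBKO}, an approximately stable orientation of a bipartite graph divides the edges between the two halves of a color palette. Our error is additive in terms of the maximum degree, so it suits lists that fill a constant fraction of the palette. We solve such instances in $O(\log^3\Delta)$ rounds and reduce general lists to them by hashing the colors. For lists from a palette of size $C$, we obtain $(\mathrm{degree}+1)$-list edge coloring in $O(\log C\log^4\Delta+\log^*n)$ rounds (Theorem~\ref{thm:list}). The bound of~\cite{BBKO} is $O(\log^7C\log^5\Delta+\log^*n)$. The two results stated in the abstract follow (Corollary~\ref{cor:edge}).

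\subsection{Related Work}

\paragraph{Scaling and Proximity.}
Proximity-based scaling for separable convex optimization goes back to Hochbaum and Shanthikumar~\cite{HS}. It is used for equilibrium computation in~\cite{HT}, and for polymatroid games by Harks~\cite{Har}. Prices with a small permitted gap are familiar from the auction algorithm of Bertsekas~\cite{Ber} and the cost scaling method of Goldberg and Tarjan~\cite{GT}. Halving a bound on the imbalance at the nodes is the excess scaling of Ahuja and Orlin~\cite{AO}. All these algorithms are analyzed in terms of the size of the whole instance.

\paragraph{Distributed Load Balancing.}
Stable assignments were used in~\cite{CHSW} to approximate optimal semi-matchings. Feuilloley, Hirvonen and Suomela~\cite{FHS} studied a related problem in which load may travel over many edges. Brandt et al.~\cite{BKRSU} introduced the \emph{token dropping game} and solved it on $h$ levels in $O(h\Delta^2)$ rounds. Their orientation algorithm plays $O(\Delta)$ such games with up to $\Delta$ levels each. We need only a constant number of them, each with a constant number of levels.

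\paragraph{Distributed Edge Coloring.}
Linial~\cite{Lin} showed that $\Omega(\log^*n)$ rounds are necessary. Panconesi and Rizzi~\cite{PR} achieved $O(\Delta+\log^*n)$ rounds for $2\Delta-1$ colors. The dependence on $\Delta$ was reduced to roughly $\sqrt\Delta$ by Fraigniaud, Heinrich and Kosowski~\cite{FHK}, to $2^{O(\sqrt{\log\Delta})}$ by Kuhn~\cite{Kuhn20}, to a quasi-polylogarithmic function by Balliu, Kuhn and Olivetti~\cite{BKO}, and to $\log^{12}\Delta$ in~\cite{BBKO}. Other algorithms have a stronger dependence on $n$, such as the $O(\log^2\Delta\log n)$ algorithm of Ghaffari and Kuhn~\cite{GK}. Their running times are incomparable with ours.

\section{Preliminaries}

\paragraph{Games.}
A game consists of finite sets $N$ of players and $E$ of resources, a nonempty set $E_i\subseteq E$ for each player $i$, and constants $b_{i,e}\in\R$ for $e\in E_i$. We write $N_e:=\{i\in N\mid e\in E_i\}$ and assume $|N_e|\le\Delta$ for all $e$. A \emph{profile} $x$ selects a resource $x_i\in E_i$ for each player. The load $\ell_e=\ell_e(x)$ is the number of players on $e$, and player $i$ pays $\ell_{x_i}+b_{i,x_i}$. We call $x$ a \emph{$K$-equilibrium} if
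\[
\ell_{x_i}+b_{i,x_i}\le \ell_f+b_{i,f}+K\qquad\text{for all } i\in N,\ f\in E_i .
\]
A player who switches to $f$ raises its load by one, so the $1$-equilibria are exactly the pure Nash equilibria. Stable assignments are the case $b=0$.

\paragraph{The LOCAL Model.}
The $n$ nodes of a network have distinct identifiers of $O(\log n)$ bits and know global parameters such as $\Delta$. In each round, every node exchanges messages with its neighbors and performs an arbitrary computation. For a game, the network joins player $i$ to the resources in $E_i$, and $i$ knows her own constants. If the players are the edges of a graph, their endpoints can simulate them with constant overhead. All our algorithms are deterministic.

\paragraph{States.}
A \emph{state} is a pair $(x,p)$ of a profile and a price vector $p\in\R^E$. We define residuals and gaps by
\[
r_e:=\ell_e-p_e,\qquad g_{i,f}:=(p_{x_i}+b_{i,x_i})-(p_f+b_{i,f}),\qquad g_i:=\max_{f\in E_i}g_{i,f}\ge0 .
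\]
If player $i$ moves to $f$ while prices stay fixed, her gap becomes $g_i-g_{i,f}$, and no other player's gaps change.

\begin{definition}
A state is a \emph{$(W,\sigma)$-state} if $0\le r_e\le W$ for all $e\in E$ and $g_i\le\sigma$ for all $i\in N$.
\end{definition}

\begin{lemma}\label{lem:state}
The profile of a $(W,\sigma)$-state is a $(W+\sigma)$-equilibrium.
\end{lemma}
\begin{proof}
For $e=x_i$ and $f\in E_i$ we have
$\ell_e+b_{i,e}\le p_e+b_{i,e}+W\le p_f+b_{i,f}+\sigma+W\le \ell_f+b_{i,f}+\sigma+W$.
\end{proof}

In the \emph{initial state}, all prices are zero and every player chooses a resource with smallest constant. This is a $(\Delta,0)$-state.

\section{Sensitivity of Equilibria}\label{sec:sens}

In this section and the next, all constants $b_{i,e}$ are integers. We show that a state with small gaps is close to an exact equilibrium. The lemmas used for this also form the last step of our algorithm.

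A state is \emph{integral} if its prices are integers. Consider an integral $(R,1)$-state with an integer $R\ge1$. Its \emph{tight graph} has node set $E$ and one arc from $x_i$ to $f$ for each pair $(i,f)$ with $g_{i,f}=1$. The \emph{height} of the state is the supremum of the numbers of arcs of directed walks in this graph. A resource is \emph{full} if $r_e=R$, and \emph{open} otherwise. An arc is \emph{live} if its tail is full and its head is open.

A \emph{drop} moves a player along one of her live arcs. The result is again an integral $(R,1)$-state, in which this player has gap zero. Hence, as long as prices are fixed, every player drops at most once, and drops delete arcs but never create any.

\begin{lemma}\label{lem:round}
Let $W$ be a positive integer and $(x,p)$ a $(W,\frac14)$-state. Then $(x,\lfloor p\rfloor)$ is an integral $(W,1)$-state of height at most $1$.
\end{lemma}
\begin{proof}
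Let $\phi_e:=p_e-\lfloor p_e\rfloor\in[0,1)$. The new residual $r_e+\phi_e$ is an integer in $[0,W+1)$. For $e=x_i$, the new gap $g_{i,f}-\phi_e+\phi_f$ is an integer below $\frac54$. If it equals $1$, then $\phi_f-\phi_e\ge\frac34$. This cannot hold on two consecutive arcs.
\end{proof}

\begin{lemma}\label{lem:raise}
Take an integral $(R,1)$-state of height at most $h$ that has no live arc, and raise the price of every full resource by $1$. The result is an integral $(R-1,1)$-state of height at most $2h+1$.
\end{lemma}
\begin{proof}
The new residuals lie in $[0,R-1]$. A gap $g_{i,f}$ grows only if $x_i$ was full and $f$ was open. In that case it was at most $0$, since there was no live arc. So all gaps remain at most $1$.

An arc of the new tight graph is either an old arc whose ends were both full or both open, or it leads from a formerly full to a formerly open resource. A walk therefore contains at most one arc of the second kind, and the parts before and after it are walks of the old tight graph.
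\end{proof}

\begin{theorem}\label{thm:sens}
Let $W$ be a positive integer and $(x,p)$ a $(W,\frac14)$-state. There is a pure Nash equilibrium $x^*$ with $|\ell_e(x^*)-\ell_e(x)|\le W$ for all $e\in E$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:round}. For $R=W,\dots,1$, perform drops until no arc is live, and then apply Lemma~\ref{lem:raise}. We arrive at an integral $(0,1)$-state $(x^*,p^*)$, and $x^*$ is a $1$-equilibrium by Lemma~\ref{lem:state}. Both $\ell_e(x^*)=p^*_e$ and $\ell_e(x)$ lie in $[\lfloor p_e\rfloor,\lfloor p_e\rfloor+W]$.
\end{proof}

\section{Reduction to States with Bounded Residuals}\label{sec:red}

For constant $W$, the proof of Theorem~\ref{thm:sens} can be carried out locally. Removing the live arcs is a token dropping game, and the bound below is that of Brandt et al.~\cite{BKRSU}. We include a proof for our setting.

\begin{lemma}\label{lem:drop}
Given an integral $(R,1)$-state of height at most $h$, where $h\ge1$ is known, we can perform drops until no arc is live in $O(h\Delta^2)$ rounds.
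\end{lemma}
\begin{proof}
Every resource $e$ numbers the players in $N_e$. A \emph{sweep} consists of steps $s=1,\dots,\Delta$. In step $s$, if $e$ is full and its $s$-th player is on $e$, this player applies to the heads of all her arcs. Every open resource with applicants accepts one of them. Every accepted player moves to one resource that accepted her. These moves are drops with distinct tails and distinct heads. We run $2h\Delta+1$ sweeps.

Call $e$ \emph{busy} in a sweep if some player of $N_e$ moves during it. Each resource is busy in at most $\Delta$ sweeps. If an arc from $e$ to $f$ is live at the start of a sweep, then $e$ or $f$ is busy in that sweep. Otherwise both loads would stay fixed and the player of the arc would apply to $f$. Then $f$ would accept a player, who would move.

A \emph{moment} is a boundary between steps, including the very beginning. Among the sweeps starting at or before moment $\tau$, let $F_e(\tau)$ count those at whose start $e$ is full, and let $O_e(\tau)$ count the others. An arc from $e$ to $f$ that is present at $\tau$ has been present from the beginning, so
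\begin{equation}\label{eq:count}
F_e(\tau)-F_f(\tau)=O_f(\tau)-O_e(\tau)\le2\Delta .
\end{equation}
Let $\mathrm{out}(e)$ and $\mathrm{in}(e)$ be the lengths of the longest walks starting and ending at $e$ in the initial tight graph. We claim that
\[
e\text{ open at }\tau\ \Rightarrow\ F_e(\tau)\le2\Delta\,\mathrm{out}(e),
\qquad
e\text{ full at }\tau\ \Rightarrow\ O_e(\tau)\le2\Delta\,\mathrm{in}(e).
\]
We prove the first implication by induction on $\mathrm{out}(e)$. It is trivial if $e$ has never been full. Otherwise let $\tau'<\tau$ be the last moment at which $e$ was full. In the following step a player dropped from $e$ to some $f$ that was open at $\tau'$. By~\eqref{eq:count} and induction,
\[
F_e(\tau)=F_e(\tau')\le F_f(\tau')+2\Delta\le 2\Delta(\mathrm{out}(f)+1)\le2\Delta\,\mathrm{out}(e).
\]
The second implication follows in the same way, using the drop that last made $e$ full.

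If an arc from $e$ to $f$ is live at the start $\tau$ of sweep $t$, then
\[
t=F_e(\tau)+O_e(\tau)\le F_f(\tau)+2\Delta+O_e(\tau)\le2\Delta\bigl(\mathrm{out}(f)+1+\mathrm{in}(e)\bigr)\le2h\Delta .
\]
So no arc is live at the start of the last sweep, and nothing changes afterwards.
\end{proof}

\begin{theorem}\label{thm:red}
Given a $(128,\frac14)$-state of a game with integer constants, we can compute a pure Nash equilibrium in $O(\Delta^2)$ rounds.
\end{theorem}
\begin{proof}
Follow the proof of Theorem~\ref{thm:sens} with $W=128$, using Lemma~\ref{lem:drop} for the drops. There are $128$ repetitions. By Lemmas~\ref{lem:round} and~\ref{lem:raise}, the height in the $t$-th one is at most $2^t-1$, which is bounded by an absolute constant.
\end{proof}

This constant is very large, and we have not tried to reduce it. Theorem~\ref{thm:red} is not used for edge coloring. It remains to compute a $(128,\frac14)$-state.

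\section{A Distributed Halving Algorithm}\label{sec:alg}

From now on the constants $b_{i,e}$ may be arbitrary reals.

\subsection{\HALVE}

The subroutine $\HALVE(W,a)$ receives a $(W,\sigma)$-state and an integer $a\ge1$. It will return a $(W/2,\sigma+W/a)$-state. With $J:=2\lceil\log_2a\rceil+3$, we require
\begin{equation}\label{eq:pre}
8J+4\le W\le2\Delta .
\end{equation}
The parameters are
\[
y:=\Bigl\lfloor\frac{W}{8J+4}\Bigr\rfloor,\qquad
D:=\Bigl\lceil\frac{\Delta}{y}\Bigr\rceil,\qquad
m:=4D+2,\qquad
L:=a(J+2)m,\qquad
\eta:=\frac{3W}{4L}.
\]
Here $y$ is the packet size, $D$ the number of packets per resource, $L$ the number of sweeps and $\eta$ the price increment. We also set
\[
\theta_t:=W-t\eta\quad(0\le t\le L),\qquad\qquad \sigma_j:=\sigma+(j+1)m\eta\quad(j\ge0).
\]
The threshold $\theta_t$ falls from $W$ to $W/4$. Resources above the threshold raise their prices, and players with large gaps try to move. In detail, \emph{sweep} $t=1,\dots,L$ works as follows.

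\begin{enumerate}
\item \textbf{Raise.} A resource $e$ is \emph{high} in this sweep if $r_e>\theta_{t-1}$, and \emph{low} otherwise. Every high resource raises its price by $\eta$. For the rest of the sweep, the \emph{surplus} of $e$ is $u_e:=r_e-\theta_t$.

\item \textbf{Classify.} The \emph{class} of player $i$ in this sweep is the largest $j\ge1$ with $g_i\ge\sigma_j$, or $0$ if there is none. If her class is $j\ge1$, her \emph{targets} are the resources $f\in E_i$ with $g_{i,f}\ge\sigma_j$. Every resource divides its current players of positive class into $D$ packets of at most $y$ players each.

\item \textbf{Move.} For $s=1,\dots,D$, perform the following \emph{step}. In (a) and (b), surpluses are taken at the start of the step.
\begin{enumerate}
\item Every resource $e$ releases those players of its $s$-th packet whose class $j$ satisfies $u_e\ge-2jy$. A released player applies to all her targets.
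\item Every resource $f$ sets a counter $z_f:=u_f$ and goes through its applicants one by one. It accepts an applicant of class $j$ if $z_f\le2jy$, and in that case increases $z_f$ by one.
\item Every accepted player moves to one resource that accepted her. All other players stay.
\end{enumerate}
\end{enumerate}

We record four facts about the parameters:
\begin{equation}\label{eq:par}
y\ge1,\qquad (2J+1)y\le W/4,\qquad \eta\le y,\qquad L<2^Jm .
\end{equation}
The first two are immediate from~\eqref{eq:pre}. For the third, note that $y\ge W/(16J+8)$ and $D\ge\Delta/y\ge4J+2$. Hence $m>16J+8$ and $\eta\le W/m\le y$. For the fourth, $\lceil\log_2a\rceil\le a-1$ gives $a(J+2)\le a(2a+3)<8a^2\le2^J$.

\subsection{\SCALE}

The main algorithm $\SCALE(w)$ takes a real number $w\ge128$ and starts from the initial state. If $\Delta\le w$, it returns this state. Otherwise it sets $\kappa:=\lceil\log_2(\Delta/w)\rceil$ and calls
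\[
\HALVE\bigl(2^kw,\ 2^{10}\cdot3^k\bigr)\qquad\text{for }k=\kappa,\kappa-1,\dots,1 .
\]
The base $3$ is chosen between $2$ and $4$. Because it exceeds $2$, the added gaps form a convergent series. Because it is less than $4$, so do the running times.

\section{Correctness}

\subsection{Correctness of \HALVE}

Directly after the price raise of a sweep,
\begin{equation}\label{eq:hl}
u_e>0\ \text{ if $e$ is high},\qquad u_e\le\eta\le y\ \text{ if $e$ is low}.
\end{equation}
The raise changes a gap $g_{i,f}$ by $-\eta$, $0$ or $\eta$. It increases the gap only if $x_i$ is high and $f$ is low.

For $j\ge1$, call a resource $e$ \emph{$j$-busy} in a sweep if at least $y$ players of $N_e$ have class at least $j$ and move in this sweep. Our first lemma says that only a busy resource can hold up a player whose gap is growing.

\begin{lemma}\label{lem:block}
Suppose that in some sweep player $i$ has class $j\ge1$ and is on a high resource $e$, and that one of her targets $f$ is low. If $i$ does not move in this sweep, then $e$ or $f$ is $j$-busy.
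\end{lemma}
\begin{proof}
Let $s$ be the step in which the packet of $i$ is handled. There are two cases.

Suppose first that $i$ is not released, so that $u_e<-2jy$ at the start of step $s$. By~\eqref{eq:hl}, there is a last step $s'<s$ at whose start $u_e\ge-2(j-1)y$. At most $y$ players leave $e$ in step $s'$, so $u_e\ge-(2j-1)y$ at its end. Thus more than $y$ players leave $e$ in the steps strictly between $s'$ and $s$. At the start of each of these steps $u_e<-2(j-1)y$, so all these players have class at least $j$. Hence $e$ is $j$-busy.

Suppose now that $i$ is released. Then $f$ rejects her, and $z_f>2jy$ at that time. Follow the counter $z_f$ through the sweep. It starts at a value of at most $y$ by~\eqref{eq:hl}, and it grows by one with each acceptance. It does not grow when it is reset for a new step, because only accepted players arrive at $f$. Consider the last time before the rejection of $i$ at which $z_f\le(2j-1)y$. More than $y$ acceptances take place between this time and the rejection. Just before each of them, $z_f>(2j-1)y-1\ge2(j-1)y$, so the accepted player has class at least $j$. These players belong to $N_f$, and they all move, though not necessarily to $f$. They are distinct, since a player applies in at most one step of a sweep. Hence $f$ is $j$-busy.
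\end{proof}

\begin{lemma}\label{lem:climb}
Suppose that player $i$ has class at least $j\ge1$ in sweep $t$. Let $t_0$ be the last sweep before $t$ in which she moved, with $t_0:=0$ if there is none. Then $t-t_0\ge2^{j-1}m$.
\end{lemma}
\begin{proof}
A player of class $j'$ who moves to a target is left with a gap below $\sigma_{j'+1}-\sigma_{j'}=m\eta$. At the beginning all gaps are at most $\sigma$. In both cases $g_i\le\sigma_0$ after sweep $t_0$. A gap grows by at most $\eta$ per sweep and $\sigma_1=\sigma_0+m\eta$. This proves the lemma for $j=1$.

Assume that the lemma holds for $j$ and all players, and put $T:=2^{j-1}m$. Any two moves of the same player with class at least $j$ are then at least $T$ sweeps apart. So in $2T$ consecutive sweeps each player makes at most two such moves, and each resource is $j$-busy at most $2\Delta/y\le2D$ times.

Suppose for contradiction that $i$ has class at least $j+1$ in sweep $t$ and that $t-t_0<2T$. We may take $t$ to be the first sweep after $t_0$ in which her class is at least $j+1$. Let $e$ be her resource after sweep $t_0$, and choose $f$ with $g_{i,f}=g_i$ after the raise of sweep $t$. During the sweeps $t_0+1,\dots,t$, the gap $g_{i,f}$ goes from at most $\sigma_j$ to at least $\sigma_j+m\eta$. So there are at least $m$ sweeps in which it increases to a value above $\sigma_j$, and at least $m-1=4D+1$ of them precede $t$.

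In each of these $4D+1$ sweeps, $e$ is high and $f$ is low. Moreover, $i$ has class exactly $j$, has $f$ as a target, and does not move. By Lemma~\ref{lem:block}, $e$ or $f$ is $j$-busy in each of them. But this can happen at most $4D$ times.
\end{proof}

\begin{theorem}\label{thm:halve}
Under condition~\eqref{eq:pre}, $\HALVE(W,a)$ turns a $(W,\sigma)$-state into a $(W/2,\sigma+W/a)$-state. Each price rises by at most $3W/4$.
\end{theorem}
\begin{proof}
Since $L<2^Jm$, Lemma~\ref{lem:climb} shows that no class ever exceeds $J$. All gaps therefore stay below $\sigma_{J+1}=\sigma+(J+2)m\eta=\sigma+3W/(4a)$.

Next we show that the residual never exceeds the current threshold by more than $(2J+1)y$. This holds initially, as $r_e\le W=\theta_0$. In a raise, the difference is unchanged for a high resource and becomes at most $y$ for a low one. After a step, $u_e$ is at most the final value of the counter $z_e$. That value is either the previous surplus or at most $2Jy+1$. At the end, \eqref{eq:par} thus gives $r_e\le\theta_L+W/4=W/2$.

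Residuals also stay nonnegative. After raising its price in sweep $t$, a resource has $r_e>\theta_t>0$. After losing players in a step, it has $u_e\ge-2Jy-y\ge-W/4$, and so $r_e\ge\theta_t-W/4\ge0$. Finally, each price rises by at most $L\eta=3W/4$.
\end{proof}

\subsection{Correctness of \SCALE}

\begin{theorem}\label{thm:scale}
For $w\ge128$, $\SCALE(w)$ returns a $(w,w/512)$-state.
\end{theorem}
\begin{proof}
The case $\Delta\le w$ is clear. Otherwise the initial state is a $(2^\kappa w,0)$-state. The call with index $k$ has $J\le2(10+2k)+3=4k+23$. Hence
\[
8J+4\le32k+188\le128\cdot2^k\le2^kw<2\Delta,
\]
which is~\eqref{eq:pre}. By Theorem~\ref{thm:halve}, the final residuals lie in $[0,w]$, and the final gaps are at most $\sum_{k\ge1}2^kw/(2^{10}3^k)=w/512$.
\end{proof}

\section{Running Time}

\begin{lemma}\label{lem:time}
$\HALVE(W,a)$ takes $O\bigl(aJ^3(\Delta/W)^2\bigr)$ rounds.
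\end{lemma}
\begin{proof}
Raising, classifying and each single step take $O(1)$ rounds. The total is $O(LD)=O(aJD^2)$. Since $y\ge W/(16J+8)$ and $W\le2\Delta$, we have $D=O(J\Delta/W)$.
\end{proof}

\begin{theorem}\label{thm:main}
Consider a game in which every resource is available to at most $\Delta$ players.
\begin{enumerate}
\item For every $K\ge129$, a $K$-equilibrium can be computed in $O(1+(\Delta/K)^2)$ rounds.
\item If the constants are integers, a pure Nash equilibrium can be computed in $O(\Delta^2)$ rounds.
\end{enumerate}
In particular, stable orientations and stable assignments can be computed in $O(\Delta^2)$ rounds.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:time}, the number of rounds of $\SCALE(w)$ is
\[
O\Bigl(1+\sum_{k\ge1}3^kk^3\,\frac{\Delta^2}{4^kw^2}\Bigr)=O\bigl(1+(\Delta/w)^2\bigr).
\]
For the first statement, take $w=512K/513\ge128$ and use Theorem~\ref{thm:scale} and Lemma~\ref{lem:state}. For the second, $\SCALE(128)$ returns a $(128,\frac14)$-state, and Theorem~\ref{thm:red} applies.
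\end{proof}

\section{Edge Coloring}\label{sec:edge}

In this section $e=uv$ denotes an edge of a graph and $d_v$ the degree of node $v$. The edge $e$ has $\deg(e):=d_u+d_v-2$ adjacent edges. In \emph{list edge coloring}, each edge must receive a color from its list $L_e\subseteq[C]:=\{1,\dots,C\}$, and adjacent edges must receive different colors. A graph is \emph{$2$-colored} if it is bipartite with sides $U,V$ and every node knows its side. We use two known results.

\begin{enumerate}
\item[(A)] (Linial~\cite{Lin}.) A proper vertex coloring with $O(\Delta^2)$ colors can be computed in $O(\log^*n)$ rounds. Applied to the line graph and followed by greedy coloring, this solves list edge coloring with $|L_e|\ge\deg(e)+1$ in $O(\log^*n)$ rounds on graphs of constant maximum degree.
\item[(B)] (Kuhn~\cite{Kuhn09}.) Suppose we are given a proper $q$-coloring of the vertices of a graph of maximum degree at most $d$, where $d\ge2$. In $O(\log^*q)$ rounds we can compute a vertex coloring with $O(1)$ colors in which every node has at most $d/2$ neighbors of its own color.
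\end{enumerate}

We begin with the connection to games, which is due to Balliu et al.~\cite{BBKO}.

\begin{lemma}\label{lem:split}
Consider a $2$-colored graph of maximum degree at most $d$ with a real number $t_e$ for each edge, and let $K\ge129$. In $O(1+(d/K)^2)$ rounds we can mark each edge red or blue so that the following holds, where $R_v$ is the number of red edges at $v$:
\[
R_u+R_v\le t_e+K\ \text{ if $e=uv$ is red},\qquad R_u+R_v\ge t_e-K\ \text{ if $e=uv$ is blue}.
\]
\end{lemma}
\begin{proof}
The nodes are the resources and the edges are the players. An edge $e=uv$ with $u\in U$ chooses between $u$ and $v$, with constants $b_{e,u}:=0$ and $b_{e,v}:=t_e-d_v$. It is red if it chooses $u$. Then $\ell_u+b_{e,u}=R_u$ and $\ell_v+b_{e,v}=t_e-R_v$. So the required inequalities are the conditions for a $K$-equilibrium, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{lemma}\label{lem:dense}
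Fix $\gamma>0$, and let $M$ be a power of two. On a $2$-colored graph with lists $L_e\subseteq[M]$ such that $|L_e|\ge d_u+d_v+\gamma M$ for all $e=uv$, list edge coloring can be solved in $O(\log^3M)$ rounds.
\end{lemma}
\begin{proof}
Let $h:=\log_2M$. At level $k$, the palette is divided into consecutive blocks of size $M_k:=M/2^k$, and each edge is assigned to one block. Let $d^B_v$ be the number of edges at $v$ assigned to block $B$. For every edge $e=uv$ assigned to $B$ we maintain
\begin{equation}\label{eq:inv}
\Gamma_e:=|L_e\cap B|-d_u^B-d_v^B\ \ge\ \gamma\,(1-k/h)\,M_k .
\end{equation}
This holds at level $0$. It implies $d^B_v\le M_k$ for all $v$.

Let $K:=\gamma M_k/(2h)$ and suppose $K\ge129$, so that $k<h$. We treat all blocks in parallel. Split $B$ into halves $B_1,B_2$, and apply Lemma~\ref{lem:split} to the edges of $B$ with $t_e:=|L_e\cap B_1|-\Gamma_e/2$. Red edges go to $B_1$ and blue edges to $B_2$. A red edge $e=uv$ satisfies
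\[
d_u^{B_1}+d_v^{B_1}\le t_e+K=|L_e\cap B_1|-\Gamma_e/2+K,
\]
and a blue one satisfies
\[
d_u^{B_2}+d_v^{B_2}\le d_u^B+d_v^B-t_e+K=|L_e\cap B_2|-\Gamma_e/2+K .
\]
Since $\Gamma_e/2-K\ge\gamma(1-(k+1)/h)M_{k+1}$, inequality~\eqref{eq:inv} holds at level $k+1$. Each level takes $O(1+(M_k/K)^2)=O(h^2)$ rounds, and there are at most $h$ levels.

Once $K<129$, we have $M_k=O(h)$, and we color all blocks greedily in parallel. For $s=1,\dots,M_k$, every node of $U$ hands its $s$-th edge in $B$ to the endpoint in $V$, together with the colors used so far. This endpoint colors the edges it receives one after another. By~\eqref{eq:inv}, a free color in $L_e\cap B$ always exists. Edges colored at the same time by different nodes are not adjacent. This takes $O(h)$ rounds.
\end{proof}

Lemma~\ref{lem:dense} needs lists that are dense in the palette. We achieve this with a small family of hash functions, obtained by a standard counting argument (cf.~Fredman and Koml\'os~\cite{FK}).

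\begin{lemma}\label{lem:sparse}
Let $s\le C$ be a positive integer. On a $2$-colored graph with lists $L_e\subseteq[C]$ such that $|L_e|\ge s$ and $d_u+d_v\le s/8$ for all $e=uv$, list edge coloring can be solved in $O(\log(2C/s)\log^3s)$ rounds.
\end{lemma}
\begin{proof}
Let $M$ be the power of two in $[8s,16s)$, and let $k:=\lfloor2\log_2(3C/s)\rfloor+1$. We claim that there are maps $\varphi_1,\dots,\varphi_k\colon[C]\to[M]$ such that every $s$-element set $S\subseteq[C]$ has $|\varphi_j(S)|\ge s/2$ for some $j$.

Choose the maps independently and uniformly at random, and reveal the values of one map on $S$ one at a time. Each value repeats an earlier one with conditional probability at most $1/8$. So more than $s/2$ repetitions occur with probability at most $2^s8^{-s/2}=2^{-s/2}$. All $k$ maps fail for $S$ with probability at most $2^{-ks/2}<(s/(3C))^s\le\binom Cs^{-1}$. The claim follows by a union bound. All nodes compute the lexicographically first such family, without communication.

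Each edge keeps exactly $s$ colors of its list and selects an index $j$ that is good for this set. We treat the indices $j=1,\dots,k$ in turn. An edge with index $j$ first deletes the colors already taken by adjacent edges, of which there are at most $s/8$. The image of its remaining list under $\varphi_j$ has size at least
\[
3s/8\ \ge\ d_u+d_v+s/4\ \ge\ d_u+d_v+M/64 .
\]
We apply Lemma~\ref{lem:dense} with $\gamma=1/64$ to the edges with index $j$, using these images as lists. Each edge then takes a remaining color that $\varphi_j$ maps to the value it received. Adjacent edges with index $j$ received different values, so they take different colors.
\end{proof}

The passage to general graphs follows the degree reduction scheme of~\cite{FHK,Kuhn20,BBKO}.

\begin{theorem}\label{thm:list}
On an $n$-node graph of maximum degree $\Delta$, list edge coloring with $L_e\subseteq[C]$ and $|L_e|\ge\deg(e)+1$ can be solved in $O(\log C\log^4\Delta+\log^*n)$ rounds.
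\end{theorem}
\begin{proof}
First compute the vertex coloring of~(A). Whenever an edge is colored, we remove it from the graph and delete its color from the adjacent lists. This preserves $|L_e|\ge\deg(e)+1$. Suppose that the remaining graph has maximum degree at most $d$, where $d\ge32$ is a power of two. We describe a \emph{phase} that reduces this bound to $s:=d/2$.

Apply~(B), which takes $O(\log^*\Delta)$ rounds. The edges whose ends have different colors fall into $O(1)$ subgraphs, one for each pair of colors, and each of these is $2$-colored. Every node divides its edges into $32$ groups of at most $d/32$ edges. We divide each subgraph further according to the pair of groups that an edge has at its ends in $U$ and $V$. This yields $O(1)$ subgraphs, each $2$-colored and with $d_u+d_v\le d/16=s/8$ on every edge. We treat them one after another. In each, we use Lemma~\ref{lem:sparse} to color the edges whose current list has at least $s$ colors, and we skip the others.

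If an edge $e$ at node $v$ is skipped, then at that time $d_v\le\deg(e)+1\le|L_e|<s$ holds in the remaining graph. If no edge at $v$ is skipped, only edges to neighbors of the same color remain at $v$, and there are at most $s$ of them. So the phase halves the degree bound. It takes
\begin{equation}\label{eq:phase}
O\bigl(\log^*\Delta+\log(2+C/d)\log^3d\bigr)
\end{equation}
rounds. We start with the least power of two $d\ge\Delta$. After $O(\log\Delta)$ phases we have $d\le16$, and we finish with~(A).
\end{proof}

\begin{corollary}\label{cor:edge}
A $(2\Delta-1)$-edge coloring can be computed in $O(\log^5\Delta+\log^*n)$ rounds. For $0<\varepsilon\le\frac12$, an edge coloring with at most $(2+\varepsilon)\Delta$ colors can be computed in $O(\log^2(1/\varepsilon)\log^3\Delta+\log^*n)$ rounds.
\end{corollary}
\begin{proof}
The first statement is Theorem~\ref{thm:list} with $L_e=[2\Delta-1]$. For the second, run the phases with these lists only while $d>\max\{16,\varepsilon\Delta/12\}$. There are $O(\log(1/\varepsilon))$ such phases, and by~\eqref{eq:phase} each takes $O(\log(1/\varepsilon)\log^3\Delta)$ rounds. If afterwards $d\le16$, we finish with~(A).

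Otherwise $d\le\varepsilon\Delta/12$. Orient each remaining edge towards its end with the larger identifier. Split every node into one copy for its outgoing edges and one for its incoming edges. The result is a $2$-colored graph of maximum degree at most $d$. Lemma~\ref{lem:dense} with $M=4d$, full lists and $\gamma=\frac12$ colors its edges with $4d$ colors. In the original graph each color class has maximum degree two, so by~(A) it can be split into three matchings. This uses $12d\le\varepsilon\Delta$ new colors.
\end{proof}

Two questions remain open. The round complexity of stable orientations now lies between $\Omega(\Delta)$ and $O(\Delta^2)$, and we do not know its exact order. We also do not know whether $2\Delta-1$ colors can be reached as fast as $(2+\varepsilon)\Delta$ colors. A better exponent in the first part of Theorem~\ref{thm:main} would improve all the bounds of this section.

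\end{document}
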